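# A sharp monomial theorem and the Huneke–Mustață–Takagi–Watanabe conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dutta derived the monomial conjecture from a case of the order ideal conjecture, through an inequality between the lengths of Tor₀ and Tor₁. We prove sharp, unconditional, quantitative forms of both conclusions. The first holds in every Noetherian local ring. It implies the Huneke–Mustață–Takagi–Watanabe conjecture on F-thresholds and multiplicities, as well as its characteristic-free form.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Noetherian local ring of dimension $d\ge1$, and let $J=(f_1,\dots,f_d)$ be a parameter ideal. Its *limit closure* is
$$J^{\lim}=\bigcup_{t\ge0}\big((f_1^{t+1},\dots,f_d^{t+1}):(f_1\cdots f_d)^t\big)\supseteq J .$$
This is the annihilator of $[1/(f_1\cdots f_d)]\in H^d_{\mathfrak m}(R)$, and it depends only on $J$. Hochster's monomial conjecture says that $J^{\lim}\ne R$.

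Dutta's main theorem [Du1, 1.4] assumes an order ideal condition and draws two conclusions. One is the monomial conjecture. The other is
$$\ell(M\otimes_TA)>\ell(\operatorname{Tor}_1^T(M,A)),\tag{1}$$
where $M$ is a Gorenstein quotient and $A$ an almost complete intersection quotient of a regular local ring $T$, meeting properly at the closed point.

### What was known

André [An] proved the monomial conjecture. Dutta's hypothesis is equivalent to it [Du2], so both conclusions are now theorems.

Huneke, Mustață, Takagi and Watanabe proposed a much stronger statement ([HMTW, §5]; stated as a conjecture in [HTW, §2]). For every $\mathfrak m$-primary ideal $\mathfrak a$ and integer $N\ge0$,
$$\mathfrak a^{N+1}\subseteq J\quad\Longrightarrow\quad e(\mathfrak a)\ge\Big(\frac d{N+d}\Big)^de(J).\tag{2}$$
In characteristic $p$, let $c^J_-(\mathfrak a)=\liminf_q \max\{r:\mathfrak a^r\not\subseteq J^{[q]}\}/q$ be the F-threshold. Then (2) implies their Conjecture 5.1:
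$$e(\mathfrak a)\ge\big(d/c_-^J(\mathfrak a)\big)^de(J).\tag{3}$$

The main earlier results are the following.

- Inequality (3) holds when $R$ is regular and $J=\mathfrak m$ [TW], following [dFEM]. More generally, it holds when $J$ is generated by powers of a regular system of parameters [HMTW]. See [RS2] for a mixed characteristic variant.
- Statements (2) and (3) hold when $R$ is graded over a field and both ideals are generated by homogeneous systems of parameters [HTW].
- For $R$ regular of equal characteristic and $J=\mathfrak m$, Demailly–Pham [DP] and Baily [Ba] proved finer threshold bounds using mixed multiplicities.

To my knowledge, (2) and (3) were open in general, even for regular $R$.

### What is new

Let $e_j=e(\mathfrak a^{[j]},J^{[d-j]})$ be the mixed multiplicities, so that $e_0=e(J)$ and $e_d=e(\mathfrak a)$.

**Theorem A.** *Let $R$ be any Noetherian local ring of dimension $d\ge1$, $J$ a parameter ideal, and $\mathfrak a$ an $\mathfrak m$-primary ideal. If $\mathfrak a^{N+1}\subseteq J^{\lim}$ for an integer $N\geq 0$, then*
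$$N+d\ \ge\ \frac{e_0}{e_1}+\frac{e_1}{e_2}+\dots+\frac{e_{d-1}}{e_d}\ \ge\ d\left(\frac{e(J)}{e(\mathfrak a)}\right)^{1/d}.$$
*In particular, (2) holds in all characteristics.*

Theorem A contains the monomial conjecture. If $1\in(x_1,\dots,x_d)^{\lim}$, then $(x_1,\dots,x_d)^d\subseteq(x_1^2,\dots,x_d^2)^{\lim}$, and the theorem gives the contradiction $2d-1\ge2d$. Our argument uses big Cohen–Macaulay algebras, so it is not an independent proof of André's theorem.

The bound is attained in every ring. Take $\mathfrak a=(x_1,\dots,x_d)$ and $J=(x_1^{n_1},\dots,x_d^{n_d})$ with $n_1\le\dots\le n_d$, and put $N=\sum(n_i-1)$. Then $e_j=n_1\cdots n_{d-j}\,e(\mathfrak a)$, so the first inequality is an equality.

As a special case, an Artinian local complete intersection of embedding dimension $d\geq1$ with $\mathfrak m^{N+1}=0$ has length at most $(1+N/d)^d$.

**Corollary B.** *In characteristic $p$ we have $c^J_-(\mathfrak a)\ge\sum_je_{j-1}/e_j$. In particular, (3) holds. If $R$ is formally equidimensional, $d\ge2$, and equality holds in (2) or (3), then some positive powers of $\mathfrak a$ and $J$ have the same integral closure.*

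The second theorem sharpens (1) and extends it to all Cohen–Macaulay modules.

**Theorem C.** *Let $T$ be a regular local ring, $I$ a proper ideal of height $h$ generated by $h+1$ elements, and $A=T/I$. Let $M\neq0$ be a finitely generated Cohen–Macaulay module of dimension $h$ with $\ell(M\otimes A)<\infty$. Then*
$$\ell(M\otimes_TA)-\ell(\operatorname{Tor}^T_1(M,A))\ \ge\ \frac{\chi(M,A)}{e(A)},$$
*where $\chi$ is Serre's intersection multiplicity. Equality occurs for every value of $e(A)$ and every positive value of the left side.*

Since $\chi(M,A)>0$ [OA, Ma], this implies (1). In mixed characteristic, Theorem C uses a result of the recent preprint [Ma], unless $M$ is a complete intersection quotient. Theorem A and Corollary B do not use [OA] or [Ma].

**Method.** Supporting a Newton region at a diagonal point is an idea from [dFEM] and [DP]. Our slicing is modelled on Newton–Okounkov bodies, and recalls Pham Hoang Hiep's inductive estimates for log canonical thresholds. We construct one convex region for each branch of the curve $f_1=\dots=f_{d-1}=0$. We then locate the diagonal point by extracting roots in absolute integral closures.

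## 2. Results used for Theorem A

In (F1) and (F2), $D$ is a complete local domain of dimension $n\geq 1$ and residue characteristic $p>0$. Its absolute integral closure is $D^+$. Every finite extension of $D$ inside $D^+$ is again such a domain.

**(F1)** The $p$-adic completion of $D^+$, which is $D^+$ itself in characteristic $p$, is a balanced big Cohen–Macaulay algebra ([HH1]; [Bh]; [BMP+, Cor. 2.10]).

Parameter ideals contain a power of $p$, so membership in their extensions can be tested after completion. For a system of parameters $x_1,\dots,x_n$ we therefore have:

- (a) $(x_1,\dots,x_n)^{\lim}\subseteq(x_1,\dots,x_n)D^+$.
- (b) If $a,b,g\in D^+$, $x_1=ab$, and $ag\in(x_1,\dots,x_n)D^+$, then $g\in(b,x_2,\dots,x_n)D^+$.

For (b), note that either $a$ is a unit or $x_2,\dots,x_n,a$ is a system of parameters of $D[a,b]$.

**(F2) Briançon–Skoda.** If $\mathfrak a$ is a parameter ideal of $D$ and $N\ge0$, then $\overline{\mathfrak a^{N+n}}\subseteq\mathfrak a^{N+1}D^+$. See [HH2, Thm. 7.1] in characteristic $p$. See [RS1, Cor. 5.1], which extends work of Heitmann, in mixed characteristic.

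**(F3) Volume equals multiplicity** [Cu, Thm. 6.5]. Let $H$ be a reduced complete local ring of dimension $n\ge1$. Let $(I_k)_{k\geq1}$ be a *graded family*, meaning ideals of finite colength with $I_kI_l\subseteq I_{k+l}$. Then the following limits exist and agree:
$$\lim_k n!\,\ell(H/I_k)/k^n=\lim_k e(I_k;H)/k^n .$$
We allow unit ideals, with multiplicity $0$. Replacing $I_k$ by $I_k\cap\mathfrak m_H$ changes neither limit.

**(F4) Mixed multiplicities** (Teissier, Rees, Rees–Sharp; see [HS, Ch. 17]). One has $e_j^2\le e_{j-1}e_{j+1}$. Suppose the residue field is infinite. For sufficiently general generators $f_1,\dots,f_d$ of $J$ and elements $z_1,\dots,z_d$ of $\mathfrak a$, each
$$\mathfrak q_j=(f_1,\dots,f_{d-j},z_1,\dots,z_j),\qquad 0\le j\le d,\tag{4}$$
is a parameter ideal, and $e(\mathfrak q_j)=e_j$.

**(F5) Passage to positive characteristic** [AS, §4]. Let $S=K[[X_1,\dots,X_r]]$, where $K$ is a field of characteristic $0$. There is a faithfully flat map, fixing the $X_i$, from $S$ to an ultraproduct $S_\infty$ of rings $S_w=K_w[[X_1,\dots,X_r]]$ with $\operatorname{char}K_w>0$.

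We use this as follows. Finitely many equations in $S$ remain true in almost all $S_w$. A bounded complex $G$ of finite free $S$-modules thus gives complexes $G_w$. By flatness, $H_i(G)\otimes S_\infty$ is the ultraproduct of the $H_i(G_w)$. The $X_i$ generate the maximal ideal of $S_\infty$. Hence, if $H_i(G)$ has finite length, possibly zero, then almost all $H_i(G_w)$ have that same length.

In particular, free resolutions and finite lengths of Tor and Koszul homology are preserved. By Serre's Koszul formula for multiplicity, a system of parameters of a quotient of $S$ gives systems of parameters of the same multiplicity.

## 3. Reduction to the main proposition

**Proposition 1.** *Let $R$ be a complete local ring of dimension $d\geq1$. Let $f_1,\dots,f_d$ and $z_1,\dots,z_d$ be elements such that all the ideals (4) are parameter ideals. Put $t_j=e(\mathfrak q_j)$, $J=\mathfrak q_0$ and $\mathfrak a=\mathfrak q_d$. Suppose $\mathfrak a^{N+1}\subseteq J^{\lim}$ with $N\geq0$, and put $c=N+d$.*

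*Then there are finitely many numbers $m_\nu>0$ and vectors $y_\nu\in\mathbb R_{>0}^d$ such that*
$$\sum_{i=1}^dy_{\nu,i}=c,\qquad\sum_\nu m_\nu=t_0,\qquad t_j\ge\sum_\nu\frac{m_\nu}{y_{\nu,1}\cdots y_{\nu,j}}\quad(1\le j\le d).$$

**Proof of Theorem A from Proposition 1.** Make the residue field infinite and complete $R$. This preserves the hypothesis and the mixed multiplicities. Choose $f_i,z_i$ as in (F4). The proposition then applies with $t_j=e_j$.

Put $x_j=e_{j-1}/e_j$ and $x_{d+1}=0$. By (F4), $x_1\ge\dots\ge x_d$. So the numbers $\theta_j=(x_j-x_{j+1})/x_1$ are nonnegative, and $\sum_{j\ge i}\theta_j=x_i/x_1$. In particular, they sum to $1$.

Since $e_0/e_j=x_1\cdots x_j$, the proposition gives
$$1\ge\sum_\nu\frac{m_\nu}{e_0}\prod_{i\le j}\frac{x_i}{y_{\nu,i}}\qquad(1\le j\le d).$$
Average these inequalities with weights $\theta_j$. Apply the weighted arithmetic–geometric mean inequality for each $\nu$, and then use $x\log(x/y)\ge x-y$. This gives
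$$1\ \ge\ \sum_\nu\frac{m_\nu}{e_0}\prod_{i=1}^d\Big(\frac{x_i}{y_{\nu,i}}\Big)^{x_i/x_1}\ \ge\ \exp\Big(\frac{x_1+\dots+x_d-c}{x_1}\Big).$$
Thus $\sum x_i\le c$. The second inequality of Theorem A is the arithmetic–geometric mean inequality for the $x_i$. ∎

**Proof of Corollary B.** The ideals $J^{[q]}$ and $J^q$ have the same integral closure. Replacing $J$ by $J^{[q]}$ therefore multiplies each ratio $e_{j-1}/e_j$ by $q$. Apply Theorem A with $N=\max\{r:\mathfrak a^r\not\subseteq J^{[q]}\}$, divide by $q$, and take the lower limit.

Equality in (2) or (3) forces all the ratios $e_{j-1}/e_j$ to coincide. Since $e(\mathfrak aJ)=\sum\binom dje_j$, we then have
$$e(\mathfrak aJ)^{1/d}=e(\mathfrak a)^{1/d}+e(J)^{1/d}.$$
In a formally equidimensional ring of dimension at least two, the theorem of Teissier, Rees–Sharp and Katz [Ka] says that this equality implies $\overline{\mathfrak a^a}=\overline{J^b}$ for some $a,b\ge1$. ∎

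## 4. Proof of Proposition 1

### 4.1. Three reductions

The conclusion depends only on $c$ and the numbers $t_j$.

First, we may assume that the residue characteristic is positive. Otherwise, write $R$ as a quotient of a power series ring over a field. For some $t$, the hypothesis says
$$(f_1\cdots f_d)^t\mathfrak a^{N+1}\subseteq(f_1^{t+1},\dots,f_d^{t+1}).$$
This amounts to finitely many equations. By (F5), it passes to a complete local ring of positive characteristic with the same $d$ and $t_j$.

Second, we may assume that $R$ is a domain. The hypothesis passes to $R/P$ for each prime $P$ with $\dim R/P=d$, and
$$t_j=\sum_P\ell(R_P)\,e(\mathfrak q_j;R/P).$$
So we can combine the data for the rings $R/P$, multiplying their weights by $\ell(R_P)$.

Third, we replace this domain by a complete local ring satisfying
$$R/(f_1,\dots,f_i)\text{ is reduced on its punctured spectrum for }0\le i<d.\tag{5}$$
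To do so, let $b_1,\dots,b_r$ generate an $\mathfrak m$-primary ideal contained in every $\mathfrak m\mathfrak q_j$. Adjoin indeterminates $U_{il}$, and let $R'$ be the completion of $R[U]_{\mathfrak mR[U]}$. Put
$$f_i'=f_i+\sum_lU_{il}b_l.$$
By Nakayama's lemma, replacing $f$ by $f'$ changes none of the ideals $\mathfrak q_jR'$. The hypothesis and the $t_j$ are therefore preserved.

After inverting any $b_l$, the ring $R[U]/(f_1',\dots,f_i')$ becomes a polynomial ring over $R[1/b_l]$, so it is reduced. Since $R[U]_{\mathfrak mR[U]}$ is excellent, (5) holds for $R'$ and $f'$.

From now on, $R$ is complete, has positive residue characteristic, and satisfies (5).

### 4.2. Flags

For $0\le i\le d-1$, a *flag of length $i$* is a chain of primes $\pi=(P_0\subset\dots\subset P_i)$ such that $\dim R/P_0=d$ and each $P_l$, $l\geq1$, is minimal over $P_{l-1}+(f_l)$. Flags of length $d-1$ are called *full* and are denoted by $\nu$.

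There are finitely many flags. Complete local domains are catenary, so $\dim R/P_l=d-l$. The elements $f_{l+1},\dots,f_d$ form a system of parameters of $R/P_l$.

By dimension, $P_l$ is minimal over $(f_1,\dots,f_l)$. Thus (5) shows that $R_{P_0}$ and all the rings $(R/(P_{l-1}+(f_l)))_{P_l}$ have length one.

For a complete local domain $D$ with parameters $x_1,\dots,x_n$, $n\ge2$, the associativity formula reads
$$e(x_1,\dots,x_n;D)=\sum_{Q\in\operatorname{Min}(D/x_1D)}\ell((D/x_1D)_Q)\,e(x_2,\dots,x_n;D/Q).$$
Apply it repeatedly, and put $m_\nu=e(f_d;R/P_{d-1})$. We obtain
$$t_0=\sum_\nu m_\nu.\tag{6}$$
For $1\leq j\leq d$, summing over flags $\pi$ of length $d-j$, we also obtain
$$t_j=\sum_\pi e(z_1,\dots,z_j;R/P_{d-j})\ \ge\ \sum_\pi e(\mathfrak a;R/P_{d-j}).\tag{7}$$

### 4.3. Slicing

Fix a flag $\pi$ of length $i$. For an ideal $I$ and $\alpha\in\mathbb N^i$, define $I[\alpha]$ recursively by
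$$I[\varnothing]=I+P_0,\qquad I[\alpha_1,\dots,\alpha_l]=\big(I[\alpha_1,\dots,\alpha_{l-1}]:f_l^{\alpha_l}\big)+P_l .$$
These ideals contain $I$ and increase with $\alpha$. Induction on $l$ gives
$$I[\alpha]\;I'[\alpha']\subseteq(II')[\alpha+\alpha'].\tag{8}$$

For $s\in\mathbb R^i_{\ge0}$, take floors coordinatewise. By (8) and monotonicity, the ideals $\mathfrak a^k[\lfloor ks\rfloor]$ form a graded family. By (F3), we may define
$$V_\pi(s)=\lim_k\frac{e\big(\mathfrak a^k[\lfloor ks\rfloor];R/P_i\big)}{k^{d-i}}.$$
This function is measurable, being a pointwise limit of step functions. Also $V_\pi(0)=e(\mathfrak a;R/P_i)$.

**Lemma 2.** *If $n=d-i\ge2$, then*
$$V_\pi(s)\ge n\sum_{\pi'}\int_0^\infty V_{\pi'}(s,u)\,du,$$
*where $\pi'$ runs over the flags of length $i+1$ extending $\pi$.*

*Proof.* Put $D=R/P_i$, $f=f_{i+1}$, $H=(D/fD)_{\rm red}$ and $I_k=\mathfrak a^k[\lfloor ks\rfloor]D$. Filter $D/I_k$ by powers of $f$. The successive quotients are $D/((I_k:f^a)+fD)$ for $a\ge0$. Hence
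$$\ell(D/I_k)\ \ge\ \sum_{a\ge0}\ell\big(H/(I_k:f^a)H\big)=k\int_0^\infty\ell\big(H/(I_k:f^{\lfloor ku\rfloor})H\big)\,du.$$
Multiply by $n!/k^n$. The left side tends to $V_\pi(s)$ by (F3).

For fixed $u$, the ideals $(I_k:f^{\lfloor ku\rfloor})H$ form a graded family. By (F3) for $H$ and the associativity formula,
$$\frac{(n-1)!}{k^{n-1}}\,\ell\big(H/(I_k:f^{\lfloor ku\rfloor})H\big)\longrightarrow\sum_{\pi'}V_{\pi'}(s,u).$$
Fatou's lemma finishes the proof. ∎

For a full flag, put $\psi_\nu=V_\nu/m_\nu$. Start from (7) and apply Lemma 2 repeatedly. This gives
$$t_j\ \ge\ j!\sum_\nu m_\nu\int_{\mathbb R_{\ge0}^{j-1}}\psi_\nu(\underbrace{0,\dots,0}_{d-j},u)\,du .\tag{9}$$
For $j=1$, the integral means evaluation at $0$.

### 4.4. The function attached to a full flag

Fix $\nu$ and write $\psi=\psi_\nu$. The normalization of the one-dimensional complete domain $R/P_{d-1}$ is a discrete valuation ring. Scale its valuation $v$ so that $v(f_d)=1$. Then $e(I;R/P_{d-1})=m_\nu v(I)$, so
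$$\psi(s)=\lim_kv\big(\mathfrak a^k[\lfloor ks\rfloor]\big)/k .$$

We have $0\le\psi\le\psi(0)$. By (8),
$$\mathfrak a^k[\lfloor ks\rfloor]\;\mathfrak a^k[\lfloor ks'\rfloor]\subseteq\mathfrak a^{2k}[\lfloor k(s+s')\rfloor].$$
Thus $\psi$ is midpoint convex. Being bounded, it is convex.

If $f_i^b\in\mathfrak a$ and $s_i\ge b$, then $\mathfrak a^k[\lfloor ks\rfloor]=R$. So $\psi(s)=0$ whenever some coordinate of $s$ is large.

The next lemma is the only place where the hypothesis $\mathfrak a^{N+1}\subseteq J^{\lim}$ is used.

**Lemma 3.** *If $0\le s_i<1/c$ for all $i\leq d-1$, then $\psi(s)\ge1/c$.*

*Proof.* Suppose not. Choose $k$ such that $v(\mathfrak a^k[\alpha])<k/c$, where $\alpha=\lfloor ks\rfloor$. Put $\rho=c/k$, so that $\rho\alpha_i<1$ for all $i$.

Unwind the definition of $\mathfrak a^k[\alpha]$ from the last step to the first. This gives $g_0\in\mathfrak a^k$ and $g_1,\dots,g_{d-1}\in R$ with
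$$g_{i-1}\equiv f_i^{\alpha_i}g_i\pmod{P_{i-1}}\quad(1\le i<d),\qquad\rho\,v(g_{d-1})<1.\tag{10}$$

Let $D_i=R/P_i$. The quotient of $D_{i-1}^+$ by a prime lying over $P_i$ is an absolute integral closure of $D_i$. We thus obtain compatible surjections
$$D_0^+\to D_1^+\to\dots\to D_{d-1}^+.$$
In any of these domains, write $g^\rho$ for a root of $X^k-g^c$. It is unique up to a root of unity, so the choice does not affect ideal membership. We claim that
$$g_i^\rho\in(f_{i+1},\dots,f_d)D_i^+\qquad(0\le i<d).\tag{11}$$

For $i=0$, we have $(g_0^\rho)^k\in(\mathfrak a^c)^k$. So $g_0^\rho$ is integral over the extension of $\mathfrak a^{N+d}$ to $D_0[g_0^\rho]$. By (F2) and (F1a),
$$g_0^\rho\in\mathfrak a^{N+1}D_0^+\subseteq JD_0^+.$$

Now suppose (11) holds for $i-1$. By (10),
$$f_i^{\rho\alpha_i}g_i^\rho\in(f_i,\dots,f_d)D_{i-1}^+.$$
The elements $f_i,\dots,f_d$ are a system of parameters of $D_{i-1}$. Hence (F1b) gives
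$$g_i^\rho\in(f_i^{1-\rho\alpha_i},f_{i+1},\dots,f_d)D_{i-1}^+.$$
The first generator is a positive fractional power of $f_i$, so it maps to zero in the domain $D_i^+$. This proves (11).

For $i=d-1$, (11) shows that $g_{d-1}^c/f_d^k$ is integral over $D_{d-1}$. Thus $\rho\,v(g_{d-1})\ge1$, contradicting (10). ∎

### 4.5. Conclusion

The convex function $\psi$ is continuous at the interior point $\sigma=(1/c,\dots,1/c)$. Lemma 3 therefore gives $\psi(\sigma)\ge1/c$. A supporting hyperplane at $\sigma$ gives real numbers $\beta_i$ with
$$\psi(s)\ge\frac1c-\sum_{i<d}\beta_i\Big(s_i-\frac1c\Big)\qquad\text{for all }s\in\mathbb R^{d-1}_{\ge0}.$$
Each $\beta_i$ is positive, because $\psi$ vanishes when $s_i$ is large.

Put $\gamma=(1+\sum\beta_i)/c$. Set $w_i=\beta_i/\gamma$ for $i<d$, and $w_d=1/\gamma$. Then $\sum_{i=1}^d w_i=c$, and
$$\psi(s)\ge\frac1{w_d}\max\Big(0,\ 1-\sum_{i<d}w_is_i\Big).$$
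For $d=1$, this is just Lemma 3 with $w_1=c$. The volume formula for a simplex now gives
$$j!\int_{\mathbb R_{\ge0}^{j-1}}\psi(0,\dots,0,u)\,du\ \ge\ \frac1{w_{d-j+1}\cdots w_d}.$$
Set $y_{\nu,i}=w_{d+1-i}$. Together with (6) and (9), this proves Proposition 1, and hence Theorem A. ∎

## 5. Proof of Theorem C

Let $\mathfrak n$ be the maximal ideal of $T$. Put $d=\dim A$ and $\delta=\ell(M\otimes A)-\ell(\operatorname{Tor}_1^T(M,A))$. If $d=0$, then $M$ is free and $\delta=\chi(M,A)$. So assume $d\ge1$.

After a flat extension, we may assume that $T$ is complete with algebraically closed residue field. By prime avoidance, write $I=(y_1,\dots,y_h,g)$ with $y$ a regular sequence on both $T$ and $M$.

We may also assume that the residue characteristic is $p>0$. Otherwise, apply (F5) to free resolutions of $M$ and $A$, to $y,g$, and to a minimal reduction of $\mathfrak nA$. This preserves $\delta$, $\chi$ and $\dim A$, and gives $e(A_w)\le e(A)$. The module $M_w$ has projective dimension at most $d$, and $M_w/yM_w$ has finite nonzero length. So $M_w$ is Cohen–Macaulay of dimension $h$.

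We use the vanishing theorem of Roberts and Gillet–Soulé: over $T$, the number $\chi$ is zero when the two dimensions sum to less than $\dim T$.

### 5.1. A duality estimate

Put $S=T/(y)$, $\Omega=(0:_Sg)$ and $W=M/yM$. Following [Du1, 1.3], tensor the sequence $0\to S/\Omega\xrightarrow{g}S\to A\to0$ with $W$. We get
$$0\to\operatorname{Tor}_1^T(M,A)\to W/\Omega W\to W\to M\otimes A\to0.$$
Thus $\delta=\ell(\Omega W)$.

Let $M^\dagger=\operatorname{Ext}^d_T(M,T)$. It is Cohen–Macaulay, with the same support and generic lengths as $M$. By the vanishing theorem, $\chi(M^\dagger,A)=\chi(M,A)$.

The module $L=M^\dagger/yM^\dagger$ is the Matlis dual of $W$, and it has finite projective dimension over $S$. By duality, $L_0=(0:_L\Omega)$ has colength $\delta$ in $L$.

Let $E$ be the injective hull of the residue field of $S$. Dualizing $0\to\Omega\to S\xrightarrow gS$ shows that $(0:_E\Omega)=gE$. Since $S$ is Gorenstein, $E$ is an increasing union of modules $S/\mathfrak q$ with $\mathfrak q$ a parameter ideal. Embedding $L$ in some $E^r$, we therefore find an exact sequence
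$$0\to L\xrightarrow{\ \iota\ }(S/\mathfrak q)^r\to C\to0,\qquad\iota(L_0)\subseteq g(S/\mathfrak q)^r .$$
Here $C$ has finite length and finite projective dimension over $S$.

For any $A$-module $B$, the map $\iota\otimes B$ factors through $(L/L_0)\otimes B$. Its kernel is a quotient of $\operatorname{Tor}_1^S(C,B)$. Filter $L/L_0$ by a composition series, as in the Hilbert–Kunz estimate of [WY, Lemma 4.2]. For each of the additive length functions $\lambda$ used below, we obtain
$$\lambda(L\otimes B)\le\delta\,\lambda(B/\mathfrak nB)+\lambda(\operatorname{Tor}^S_1(C,B)).\tag{12}$$

### 5.2. The choice of $B$

Put $T'=T[\sqrt p]$ if $T$ is unramified of mixed characteristic, and $T'=T$ otherwise. Let $D$ be a $d$-dimensional domain quotient of $A\otimes_TT'$. We use a $D$-module $B$ and a length function $\lambda$ with three properties:

1. $\lambda(H_i(x;B))=0$ for $i>0$ and every system of parameters $x$ of $D$.
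2. $\lambda(B/\mathfrak nB)\le e(\mathfrak nD)$.
3. $\sum_i(-1)^i\lambda(\operatorname{Tor}_i^T(M^\dagger,B))=\chi(M^\dagger,D)$.

If $D$ has characteristic $p$, take $B=D^{1/q}$ and $\lambda=q^{-d}\ell$. Properties 1 and 2 hold up to errors tending to zero as $q\to\infty$, by [BHM, Thm. 5.4] and the inequality $e_{HK}\le e$. Property 3 follows from the vanishing theorem. In this case, let $q\to\infty$ in what follows.

Otherwise, take $B$ to be the perfectoidization of $D$ used in [CLMST], and $\lambda$ to be Faltings' normalized length. Properties 1 and 2 are proved in [CLMST, §4]. Property 3 is [Ma, Thm. 2.2], following [OA], applied over the ramified regular ring $T'$ to a prime filtration of $M^\dagger\otimes T'$. If $M=T/(x)$ is a complete intersection, it follows instead from the equality $\lambda(B/xB)=e(x;D)$ of [CLMST, §4].

Let $G$ be the minimal $S$-free resolution of $L$ or of $C$. It has length $d$. Choose parameters $x$ of $S$ annihilating that module. They act null-homotopically on $G$, so $G[d]$ is a direct summand of $G\otimes K(x)$. Thus $H_i(G\otimes B)$ is a summand of $H_{i+d}(G\otimes K(x;B))$.

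The latter module has a finite filtration by subquotients of finite sums of the $H_l(x;B)$ with $l\ge i$. Property 1 therefore gives $\lambda(H_i(G\otimes B))=0$ for $i>0$.

Since $\operatorname{Tor}_i^T(M^\dagger,B)=\operatorname{Tor}_i^S(L,B)$, inequality (12) and properties 2 and 3 yield
$$\chi(M^\dagger,D)\le\delta\,e(\mathfrak nD).$$
Sum over the components $D$ with their generic lengths, and divide by the rank of $T'$ over $T$. This gives $\chi(M,A)\le\delta\,e(A)$.

### 5.3. Sharpness

Suppose $M=T/(x)$ is a complete intersection. Then $L=S/(x)\subseteq E$, and $L_0$ is the kernel of $L\to E/gE=H^d_{\mathfrak n}(A)$. Hence
$$\delta=\ell\big(A/(xA)^{\lim}\big).$$

For $n,a\ge1$, take
$$T=k[[s,t,u,v,w]],\qquad I=(u^n,v^n,su-tv),\qquad x=(s,t,w^a).$$
The only minimal prime of $A$ is $(u,v)$, with generic length $n$. Thus $e(A)=n$ and $\chi(M,A)=na$.

In $A$ we have $stu=t^2v$ and $stv=s^2u$. So $u,v\in(xA)^{\lim}$, and therefore $\delta\le a$. The inequality just proved forces $\delta=a$. This completes the proof of Theorem C. ∎

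**Remark.** Tavanfar [Ta] restated the complete intersection case of (1) as follows: for parameters $x$ of an almost complete intersection $(A,\mathfrak m)$, the ideal $(x):\mathfrak m$ annihilates $H_1(x;A)$. His Question 1.1 asks whether it annihilates every $H_i(x;A)$ with $i\ge1$. The answer is no.

Take $A=k[[s,t,u,v]]/(u^4,v^4,su-tv)$ and $x=(s^2,t^2)$. The identities above give $st\in(x):\mathfrak m$. Also $u^2v^2\in(0:_Ax)=H_2(x;A)$. The monomials equivalent to $stu^2v^2$ under $su=tv$ are itself, $s^2u^3v$ and $t^2uv^3$. None is divisible by $u^4$ or $v^4$, so $st\cdot u^2v^2\ne0$ in $A$.
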